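\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\sms}{\smallsetminus}
\newcommand{\ve}{\varepsilon}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Q}[Thm]{Question}

\begin{document}
\title{Linear manifolds of large rank in the minimal stratum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $\GL_2^+(\RR)$-orbit closure in $\Omega M_g(2g-2)$ of rank at
least $C(\log g)^2$ is a component of the stratum, or comes from a stratum of
one-forms or of quadratic differentials by a covering construction. This was
known for rank greater than $g/2$. The covering is built from the separatrix
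diagram of a periodic direction.
\end{abstract}
\maketitle

\section*{Introduction}

Periods provide every stratum of $\Omega M_g$ with a linear structure. M\"oller
\cite{Mo08} divided the study of $\GL_2^+(\RR)$-orbit closures into three
problems: to show that they are linear manifolds, to show that they are
algebraic, and to classify them. The first two were solved by Eskin, Mirzakhani
and Mohammadi (\cite{EM18}, \cite{EMM15}) and by Filip (\cite{Fi16}). This paper
is about the third.

The \emph{rank} of an orbit closure is half the dimension of the image of its
tangent space in absolute cohomology. Mirzakhani conjectured that in rank at
least two there are only strata and loci of covers of strata. In rank two this
is false (\cite{MMW17}, \cite{EMMW20}, \cite{Con26}). No exception of higher
rank is known, and the conjecture is now posed for rank at least three
(\cite{AW23}). It holds in the hyperelliptic components (\cite{Ap18}) and for
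the contractive orbit closures of \cite{Con26}. Without such hypotheses it has
been proved only when the rank is comparable to the genus. For rank $g$ this is
due to Mirzakhani and Wright (\cite{MW18}), after the trichotomy of \cite{Mo08}
in the generic stratum. Apisa and Wright (\cite{AW23}) reached rank $g/2+1$, and
rank $(g+1)/2$ in the minimal stratum. Our main result is:

\medskip\noindent
{\bf Theorem~\ref{main}.} There is an absolute constant $C$ such that every
orbit closure $\cM\subset\Omega M_g(2g-2)$ of rank at least $C(\log g)^2$ is one
of the following:
\begin{itemize}
\item[(i)] a connected component of the stratum,
\item[(ii)] the locus of canonical double covers of a component of a stratum of
quadratic differentials with one zero, of odd order, and simple poles,
\item[(iii)] a locus of covers, branched only over the zero, of all the surfaces
in a locus (i) or (ii) of smaller genus.
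\end{itemize}

\medskip\noindent
{\bf Corollary~\ref{gap}.} An orbit closure in $\Omega M_g(2g-2)$ that does not
consist of covers of one-forms of smaller genus has rank less than $C(\log g)^2$
or at least $g/2$. An orbit closure in this stratum that is not defined over
$\QQ$ has rank less than $C(\log g)^2$.

\medskip
The theorem does not settle the conjecture. Smaller ranks and strata with
several zeros are not treated here.

In the range of \cite{AW23} the Riemann--Hurwitz formula leaves room for
coverings of degree two only. In our range the degree can be almost as large as
$g$, and the covering has to be constructed. We look for it at the zero, as a
group of rotations of the horizontal prongs.

In Section~\ref{secdiag} we describe how a separatrix diagram changes when a
family of short saddle connections is rotated. Section~\ref{sectan} deduces from
the boundary theory of \cite{MW17}, \cite{CW21} and \cite{AW23} that such a
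family carries a cycle dual to a tangent vector. The size of the rank enters in
Section~\ref{secext}: too many dependencies between families would force
exponentially many cylinders. In Section~\ref{secframe} we show that smallest
systems of independent families are periodic around the zero. In
Section~\ref{secper} a maximum principle spreads the periodicity to the whole
diagram, and Section~\ref{secproof} concludes.

\section{Diagrams, flats and twists}\label{secdiag}

Let $\cM\subset\Omega M_g(2g-2)$ be an orbit closure of rank $r$. It is properly
immersed, and a point of $\cM$ always comes with a branch. The real tangent
space is symplectic (\cite{AEM17}) of dimension $2r$. Let $V\subset H_1(X,\RR)$
be its Poincar\'e dual and let $\ell:H_1(X,\RR)\to V$ be the symplectic
projection. We write nearby points of $\cM$ as $x+iy$ with $x,y\in V$, so that a
cycle $\gamma$ has period $\langle\ell(\gamma),x+iy\rangle$. We call
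$\ell(\gamma)$ the \emph{vector} of $\gamma$. A cycle is \emph{tangent} if its
class lies in $V$.

\medskip\noindent{\bf Diagrams}\newline
A horizontally periodic surface in $\cM$ is \emph{special} if the core curves of
all its horizontal cylinders have proportional vectors.

\begin{Lemma}\label{special}
The closure of every horocycle orbit in $\cM$ contains a horizontally periodic
surface $X_1$. Some special surface is a limit of surfaces in $\cM$ obtained
from $X_1$ by shearing and stretching horizontal cylinders.
\end{Lemma}

\begin{proof}
The first statement is in \cite{SW04}. Shear $X_1$ so that it has no vertical
saddle connection. By \cite{Wr15} we may scale the heights in any maximal family
of horizontal cylinders with proportional vectors. Keep one family and let the
other heights tend to zero. The vertical flow is minimal, so vertical segments
that avoid this family cross boundedly many cylinders. Hence a saddle connection
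whose length tends to zero would be vertical, and the path converges in the
stratum (compare \cite{AW23}, Section~4).
\end{proof}

The horizontal saddle connections of a special surface, oriented to the right,
are its \emph{edges}. Their ends are the $N=4g-2$ horizontal prongs at the zero.
We call these \emph{slots} and number them counterclockwise by $\ZZ/N$. The two
slots of an edge have opposite parity. We say that $h$ \emph{precedes} $h+1$,
and that these two slots are \emph{adjacent}. A set of edges precedes another if
one of its slots does. The edges, with their slots and vectors, form the
\emph{diagram} of the surface.

Since there is one zero, the core curves $c_i$ are independent in homology, and
there are at most $g$ of them. If $h_i$ are the heights, $c=\sum h_ic_i$ is dual
to ${\rm Im}\,\omega$ and hence tangent. All $\ell(c_i)$ are proportional, so
\begin{equation}\label{core}
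\text{a tangent combination of the $c_i$ is a multiple of $c$.}
\end{equation}
It follows that the vectors of the edges span $c^\perp\subset V$. The lengths
$\langle\ell(\gamma),x\rangle\geq0$ define a polyhedral cone in $V/\RR c$. Its
interior points give special surfaces in $\cM$ with the same diagram.

A \emph{flat} is the set $F$ of edges of length zero at a non-zero point of this
cone. It contains no boundary circle of a cylinder, since all circumferences are
proportional. We write $\langle F\rangle$ for the span of its vectors and
$\dim F$ for the dimension of this span. Disjoint sets of edges
$\Gamma_1,\dots,\Gamma_n$ outside $F$ form a \emph{frame over $F$} if each
$F\cup\Gamma_i$ is a flat of dimension $\dim F+1$ and $F\cup\bigcup\Gamma_i$ is
a flat of dimension $\dim F+n$. The $\Gamma_i$ are called \emph{classes over
$F$}. A class over $\emptyset$ is a \emph{facet}, and a frame over $\emptyset$
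is just a \emph{frame}. In a class $\Gamma$ over $F$ we write
$\ell(\gamma)\equiv\lambda_\gamma\ell_\Gamma$ modulo $\langle F\rangle$, with
\emph{weights} $\lambda_\gamma>0$. The \emph{size} $|\Gamma|$ is the number of
edges.

\begin{Lemma}\label{lift}
Let $F_0\subset F$ be flats and let $(\Gamma_i)$ be a frame over $F$. There are
subsets $\Gamma_i'\subset\Gamma_i$ that form a frame over $F_0$. If $F\sms F_0$
is a facet $\alpha$ and
$\ell(\gamma)\equiv\lambda_\gamma(\ell_{\Gamma_i}+x_\gamma\ell_\alpha)$ modulo
$\langle F_0\rangle$, then $\Gamma'_i$ is the set where $x_\gamma$ is minimal.
\end{Lemma}

\begin{proof}
Choose lengths on $F$ that vanish exactly on $F_0$ and are otherwise generic.
Decrease the length of each $\ell_{\Gamma_i}$ until the first edges of
$\Gamma_i$ have length zero. Then add a large multiple of a point defining
$F\cup\bigcup\Gamma_i$.
\end{proof}

\noindent{\bf Twists}\newline
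Let $F$ be a flat and $h$ a slot outside $F$. If $h+1$ is a slot of $F$, follow
that edge to its other slot and pass to the next slot. Repeat this until a slot
$s(h)$ outside $F$ is reached. The edges followed form the \emph{run} of $h$.
The orbits of the permutation $s$ are the \emph{tracks} of $F$.

Let $x_0$ define $F$ and let $x$ be positive on $F$. For small $\ve$ the surface
$x_0+\ve x+ic$ looks near $F$ like the graph $F$ with a half-plane attached
between $h$ and $s(h)$ for each $h$. Replacing $\ve$ by $\ve e^{-i\theta}$
rotates this piece and changes the rest by $O(\ve)$. This is the plumbing of a
differential with two levels (\cite{BCGGM}). The periods stay in $V+iV$, so the
path stays in $\cM$. At $\theta=\pi$ the edge that ended at $h$ ends at $s(h)$,
and the surface is special again. We call its diagram the \emph{twist} at $F$.
Explicitly:
\begin{itemize}
\item The edges of $F$ keep their slots, and their vectors change sign.
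\item Any other end moves from $h$ to $s(h)$. We say that it \emph{slides} if
its run is not empty. In homology the new edge is the old one plus its two runs.
\item The cylinders persist, and edges outside $F$ stay on the same boundary
circles.
\item Flats that contain $F$ or are contained in $F$ remain flats.
\end{itemize}
The inverse twist is given by the mirror image of this rule. Until
Section~\ref{secproof} we consider only the diagrams obtained from a given one
by twists and their inverses. Let $\mu$ be the smallest size of a facet in any
of them. Facets of size $\mu$ are \emph{minimal}.

Let $\alpha$ be a facet. The \emph{signal} $A_\alpha(h)$ of a slot outside
$\alpha$ is the sequence whose $n$-th term, $n\in\ZZ$, is the total weight of
the run of $s^n(h)$. It is periodic and non-negative. Since there is only one
zero, it is \emph{never identically zero}. It determines the distances from $h$
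to the next and to the previous slot of $\alpha$, which we call the forward and
backward \emph{gaps}. A weighted set of edges $\Gamma$ is
\emph{$\alpha$-uniform} if $(A_\alpha(h)+A_\alpha(h'))/\lambda_\gamma$ is the
same for all its edges $\gamma=\{h,h'\}$. If $(\alpha,\Gamma)$ is a frame, this
means that $\Gamma$ remains a facet under all twists at $\alpha$. By
Lemma~\ref{lift} that is the case if $\Gamma$ is minimal.

\medskip\noindent{\bf Bundles}\newline
Let $H\subset\ZZ/N$ be a subgroup of index $m$. An \emph{$H$-bundle} is a set of
edges with equal vectors that either pairs off the slots of one coset, or
matches the slots of one coset with those of another. Its \emph{stabilizer} is
that of its set of slots. Note that $H$ is determined by its order, which is not
divisible by $4$.

Let $\alpha$ be a facet and an $H$-bundle. No two of its slots are adjacent,
since otherwise it would contain a boundary circle. So its runs have at most one
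edge. A twist at $\alpha$ moves cosets to cosets and $H$-bundles to $H$-bundles.

\begin{Lemma}\label{separate}
If the stabilizer of $\alpha$ is $H$, then $A_\alpha(h)+A_\alpha(h')$ determines
the unordered pair of cosets of $h$ and $h'$. If $m>5$, it suffices to know this
sequence up to an additive constant.
\end{Lemma}

\begin{proof}
On the cosets outside $\alpha$ the map $s$ has one cycle, or two cycles of
lengths $p_1,p_2$ with $p_1+p_2=m-2$. Here $p_1\neq p_2$, because the stabilizer
is $H$. The signals of the cosets in a cycle of length $p$ are the indicator
functions of the residue classes modulo $p$. The mean values $2/p_1$,
$1/p_1+1/p_2$, $2/p_2$ are distinct, and even distinct modulo $1$ if $m>5$. So
we know which cycles occur. If only one occurs, the claim is clear. If both
occur, note that a non-zero difference of two indicator functions modulo $p$ has
support of density $2/p$.
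\end{proof}

\section{Tangent cycles}\label{sectan}

Shrinking a flat $F$ to zero gives a surface whose components correspond to
those of $X\sms F$. We use the following facts.

\begin{Thm}[\cite{MW17}, \cite{CW21}, \cite{AW23} Section 3]\label{bdry}
The limit lies in an invariant subvariety $\cM_F$ of a product of strata, with
tangent space $\langle F\rangle^\perp\subset V$.
\begin{itemize}
\item[i)] The image of this space in the absolute cohomology of the limit is
symplectic, and the intersection form pulls back to that of $V$.
\item[ii)] If $\cM_F$ is not a product, then the absolute periods on any one
component locally determine the absolute periods on all components.
\end{itemize}
\end{Thm}

In our situation $\cM_F$ is not a product. Indeed every component contains a
horizontal cylinder, and all circumferences are proportional. The next lemma is
a form of the analysis of rank reducing degenerations in \cite{AW23}.

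\begin{Lemma}\label{carry}
The vector $\ell_\Gamma$ of a facet is the class of a cycle supported on
$\Gamma$.
\end{Lemma}

\begin{proof}
It lies in the radical of $\ell_\Gamma^\perp$. By i) it has intersection number
zero with all closed curves in $X\sms\Gamma$. Now apply Lefschetz duality.
\end{proof}

\begin{Lemma}\label{cross}
Let $v\in V\sms\langle F\rangle$ be orthogonal to the radical of
$\langle F\rangle$. Then every component of $X\sms F$ contains a closed curve
that has non-zero intersection number with $v$.
\end{Lemma}

\begin{proof}
Write $v=v_1+v_2$ with $v_1\in\langle F\rangle$ and
$v_2\in\langle F\rangle^\perp$. The facets in $F$ span $\langle F\rangle$, so
$v_1$ is supported on $F$. If the claim fails for one component, then by ii) the
tangent vector $v_2$ has no absolute periods on any component. By i) it lies in
the radical of $\langle F\rangle^\perp$, hence in $\langle F\rangle$.
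\end{proof}

We call a bundle \emph{good} if the sum of its edges is tangent. A twist at a
good $H$-bundle changes the sum of any other $H$-bundle by a tangent cycle, so
it preserves goodness.

\begin{Lemma}\label{good}
A facet $\Gamma$ that is a bundle is good.
\end{Lemma}

\begin{proof}
A neighborhood of $\Gamma$ has one boundary curve $b_e$ for each track $e$. Let
$2\kappa_e$ be the length of the track and $L$ a common multiple of the
$\kappa_e$. Rotating $\Gamma$ by $2\pi L$ goes around a boundary divisor of the
compactification of \cite{BCGGM}. The monodromy is the product of the
$L/\kappa_e$-th powers of the Dehn twists along the $b_e$. Since $\cM$ is
algebraic, its logarithm preserves $V$ (see \cite{Be23}, \cite{BDG22}). So
$z=\sum_e\kappa_e^{-1}\langle b_e,x\rangle\,b_e$ is tangent for $x\in V$.

Take $\langle\ell_\Gamma,x\rangle=1$. The cycle of Lemma~\ref{carry} has
intersection number zero with all edges of $\Gamma$, so it is a combination of
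the $b_e$. Hence some $\langle b_e,x\rangle$ is non-zero, and
$\langle z,x\rangle>0$. Up to a common factor, the coefficient of an edge
$\{h,h'\}$ in $z$ is the sum of the alternating means of $A_\Gamma(h+1)$ and
$A_\Gamma(h'+1)$. It is therefore the same for all edges of the bundle.
\end{proof}

\section{Extending a flat}\label{secext}

The aim of this section is to show:

\begin{Prop}\label{extend}
There is an absolute constant $C_0$ with the following property. Let $F$ be a
flat with $r\geq C_0(\dim F+\log g)\log g$. After twists at flats containing $F$
there is a facet $\alpha$ that is also a class over $F$ and has no slot adjacent
to a slot of $F$.
\end{Prop}

These twists change neither the slots of $F$ nor the linear relations between
its vectors. We start with a counting argument that uses only twists.

\begin{Lemma}\label{sparse}
Suppose that $\dim F+9t(\log_{6/5}(2g)+2)<2r-1$. After twists at flats
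containing $F$ there is a frame of $t$ classes over $F$, none of which precedes
another.
\end{Lemma}

\begin{proof}
We build flats $F=F^0\subset F^1\subset\cdots$. At each step we add a class of
the smallest size $\nu_a$ that occurs over $F^a$ after twists at flats
containing $F^a$. Since $\nu_a<2g$, there is an $a$ with
$\nu_{a+j}<\frac65\nu_a$ for $0\leq j<9t$. Put $F'=F^a$ and $\nu=\nu_a$, and let
$E_1,\dots,E_{9t}$ be the classes added next.

The flat $F^{a+9t}$ contains at least $9t$ classes over $F'$. Each lies in one
$E_j$ and has size at least $\nu$. So every $E_j$ contains exactly one of them,
say $\Gamma_j$ with vector $\ell_j$, and $|E_j\sms\Gamma_j|<\nu/5$. Modulo
$\langle F'\rangle$, the vector of an edge of $E_j$ is a non-negative
combination of $\ell_1,\dots,\ell_j$ that involves $\ell_j$.

In the twist at $F'\cup\Gamma_i$ at most $2|\Gamma_i|<\frac{12}5\nu$ runs meet
$\Gamma_i$. So at most four other $\Gamma_j$ have $\nu/2$ or more edges with
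such a run. We may thus choose a set $I$ of $t$ indices that contains no such
pair $(i,j)$. Let $G$ be the flat spanned by $F'$ and the $\Gamma_i$, $i\in I$.

Let $i\in I$. Suppose that an edge of $G\sms(F'\cup\Gamma_i)$ involves $\ell_i$,
or has a run that meets $\Gamma_i$. After the twist at $F'\cup\Gamma_i$ it has a
negative coefficient on the new vector $-\ell_i$ of $\Gamma_i$. Hence so does
some class $Q\subset G$ over $F'$. This class lies in $E_i\cup E_j$ for one
$j\in I\sms\{i\}$. It misses $\Gamma_i$, and its edges in $\Gamma_j$ have runs
meeting $\Gamma_i$. So $|Q|<\nu/5+\nu/5+\nu/2<\nu$, which is impossible.

Hence $(\Gamma_i)_{i\in I}$ is a frame over $F'$ in which no class precedes
another. Now apply Lemma~\ref{lift}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{extend}]
Let $f=\dim F$. Take a frame $(\Gamma_i)$ as in Lemma~\ref{sparse}, where $t$ is
the least integer greater than $10f+8\log_2g$. By Lemma~\ref{lift} choose a
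frame of facets $\alpha_i\subset\Gamma_i$, with vectors $\ell_i$. Suppose that
none of them is as required. Up to passing to the mirror image, there is then a
set $I$ of at least $t/2$ indices $i$ for which $\alpha_i\neq\Gamma_i$ or $F$
precedes $\alpha_i$.

Twist at $\bigcup_{i\in I}\alpha_i$. For each $i\in I$ some edge of
$F\cup\Gamma_i$ now has a negative coefficient on $-\ell_i$. Hence so does some
facet $Q_i\subset F\cup\bigcup_I\Gamma_j$. Since the $\Gamma_j$ are not
adjacent, a run lies in a single $\alpha_j$, and an edge of $\Gamma_j$ slides
only along $\alpha_j$. So modulo $\langle F\rangle$ the vector of $Q_i$ involves
$\ell_i$ and at most one other $\ell_{i'}$.

Let $q_i$ and $\sigma_j$ be the cycles on $Q_i$ and $\alpha_j$ given by
Lemma~\ref{carry}. We regard them as cycles of the untwisted diagram, so $q_i$
is supported on $Q_i$ and its runs. Subtracting from $q_i$ a non-zero multiple
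of $\sigma_i$ and a multiple of $\sigma_{i'}$ gives a tangent cycle $w_i$ with
class in $\langle F\rangle$. It is supported on
$Q_i\cup\alpha_i\cup\alpha_{i'}$.

We now let a subset $J$ grow from $\emptyset$ to $I$. Put
$F_J=F\cup\bigcup_J\Gamma_j$, and take any $i\in I\sms J$. If $\ell_i$ is not
orthogonal to the radical of $\langle F_J\rangle$, we add $i$ to $J$. This
lowers the dimension of the radical by one. Otherwise we \emph{record} $w_i$ and
add $i$ and $i'$. This raises it by at most two. If $n$ cycles get recorded,
then $|I|\leq f+4n$, so $n>f+\log_2g$.

All but $f$ of the recorded $w_i$ are homologous to a combination of earlier
ones. The difference is then the boundary of a combination of cylinders, that
is, of a function $b_i$ on the set of cylinders. We claim that $b_i$ is
non-constant on every joint level set of the earlier functions. This gives more
than $g$ cylinders, a contradiction.

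Let $J$ be the index set just before $w_i$ is recorded. The earlier cycles are
supported on $F_J$, so the level set contains a component $Z$ of $X\sms F_J$.
They also vanish on $Q_i$, since their facets do not involve $\ell_i$ and are
therefore disjoint from $Q_i$. By Lemma~\ref{cross} there is an edge
$\gamma\in\alpha_i$ in $Z$ with $\sigma_i(\gamma)\neq0$. If $w_i(\gamma)\neq0$,
then $b_i$ jumps across $\gamma$. Otherwise $q_i(\gamma)\neq0$, so $\gamma$ lies
in a run of an edge $e\in Q_i$ with $q_i(e)\neq0$. Then $e$ and $\gamma$ border
a common cylinder, and $b_i$ jumps across $e$. In both cases the earlier
functions do not jump.
\end{proof}

\section{Reduced frames}\label{secframe}

Put $k=\lceil4\log g\rceil+500$. From now on we assume $r\geq C(\log g)^2$, with
$C$ so large that Proposition~\ref{extend} applies to all flats of dimension at
most $4k$. All frames below have at most $4k$ facets. A frame $(\Gamma_i)$ is
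\emph{reduced} if there is no frame $(\Gamma'_i)$, in any diagram, with
$|\Gamma'_i|\leq|\Gamma_i|$ for all $i$ and strict inequality for some $i$.

\begin{Lemma}\label{reduced}
In a reduced frame every facet is uniform with respect to every other one. There
is a frame with the same sizes in which no two slots are adjacent.
\end{Lemma}

\begin{proof}
Call a \emph{fan} a facet $\Gamma_1$ together with a frame
$\Gamma_2,\dots,\Gamma_n$ over $\Gamma_1$. Among the fans whose sizes are
bounded by those of the given frame, consider one of least total size. Let $F$
be its flat. We show that it is a frame.

Take $\alpha$ as in Proposition~\ref{extend} and twist repeatedly at $\alpha$.
Two applications of Lemma~\ref{lift} give a fan whose classes are subsets of the
$\Gamma_i$. By minimality they are the whole $\Gamma_i$. So $F$ remains a flat,
with the same linear relations. Equivalently, the sums
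$A_\alpha(h)+A_\alpha(h')$ satisfy all linear relations between the vectors of
the edges $\{h,h'\}$ of $F$.

These twists create no adjacent slots in $F$, because $\alpha$ was not adjacent
to $F$. On the other hand two given adjacent slots are separated by a run of
$\alpha$ at some time. Repeating this with new facets $\alpha$, we may assume
that no two slots of $F$ are adjacent.

Choose $\alpha$ once more. For $\gamma=\{h,h'\}\in F$ let $\rho(\gamma)>0$ be
the mean value of $A_\alpha(h)+A_\alpha(h')$. We have seen that $\rho$ is a
linear function of $\ell(\gamma)$. Now twist once at $\Gamma_1$. No end of $F$
or of $\alpha$ slides, so all ends stay on their tracks of $\alpha$, and $\rho$
is unchanged. The new fan has the same size, so $\rho$ is also a linear function
of the new vectors. But these differ from the old ones only by a sign on
$\Gamma_1$. Subtracting, we find a linear function that vanishes on
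$F\sms\Gamma_1$ and not on $\Gamma_1$. Hence the fan is a frame.

Since the given frame is reduced, this fan has the same sizes. Therefore the
twists of the given frame at $\Gamma_1$ are fans of least size, and so they are
frames. The same holds for the other facets.
\end{proof}

Uniformity concerns the sum over the two ends of an edge. The next lemma
separates the ends.

\begin{Lemma}\label{ends}
Let $(\alpha,\alpha')$ be a frame. Suppose that $\alpha$ is $\alpha'$-uniform
and that neither $\alpha$ nor $\alpha'$ precedes $\alpha$. Let $\Gamma$ be a
weighted set of other edges that precedes $\alpha$. Suppose that $\Gamma$ is
$\alpha$-uniform, and $\alpha'$-uniform both before and after one twist at
$\alpha$. Then either both ends of every edge of $\Gamma$ precede $\alpha$, or
exactly one end of every edge does. In the second case
$A_{\alpha'}(h)/\lambda_\gamma$ takes one value on the ends that precede
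$\alpha$ and one value on the others.
\end{Lemma}

\begin{proof}
Write $A=A_{\alpha'}$, and let $q$ delay a sequence by one step. If $\{b,t\}$ is
an edge of $\alpha$, the end at $b-1$ has signal $qA(b)$. The twist moves it to
$t+1$, while $\alpha'$ and the ends that do not slide move by one. So its new
signal is $A(t)$, and the other ends keep theirs. Summing over the sliding ends
of an edge $\gamma$, we see that $\sum(A(t)-qA(b))$ is $\lambda_\gamma$ times a
fixed sequence. So is $\sum(A(t)+A(b))$, because $\alpha$ is $\alpha'$-uniform
and $\Gamma$ is $\alpha$-uniform. Hence so is $(1+q)\sum A(t)$. Since
$A(t)_{-1}=0$, so is $\sum A(t)$, and then $\sum qA(b)$.

Thus the sum of $A$ over the sliding ends of $\gamma$ is proportional to
$\lambda_\gamma$, and so is the sum over the other ends. Since signals are
non-negative and non-zero, the lemma follows.
\end{proof}

We say that a set of edges has \emph{one type} for $H$ if all its edges have the
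same weight and the same unordered pair of cosets. It then has at most $|H|$
edges.

\begin{Cor}\label{onetype}
Let the facet $\alpha$ be a bundle with stabilizer $H$, and let $\Gamma$ be
$\alpha$-uniform. Suppose that, whenever $\Gamma$ precedes $\alpha$ after twists
at $\alpha$, there is an $\alpha'$ as in Lemma~\ref{ends}. Then $\Gamma$ has one
type for $H$.
\end{Cor}

\begin{proof}
At every time all edges have the same number of sliding ends. So
$A_\alpha(h)+A_\alpha(h')$ does not depend on the edge. Hence the weights are
equal, and Lemma~\ref{separate} applies.
\end{proof}

Consider a reduced frame with at least seven facets. Every facet $\Gamma$
precedes any other facet $\alpha$ after some twists at $\alpha$, and then all
its edges do. So $|\Gamma|\leq2|\alpha|$, and at most four facets precede
$\alpha$ at a time. A facet $\alpha'$ as in Lemma~\ref{ends} is therefore always
available. Start from a frame without adjacent slots and twist at $\alpha$ until
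$\Gamma$ precedes $\alpha$. By the lemma and its mirror image, the number of
slots of $\Gamma$ preceding $\alpha$ lies both in $\{|\Gamma|,2|\Gamma|\}$ and
in $\{|\alpha|,2|\alpha|\}$. In particular:
\begin{equation}\label{sizes}
\text{if such a frame contains a minimal facet, all its sizes are $\mu$ or $2\mu$.}
\end{equation}

\begin{Prop}\label{periodic}
Suppose that a reduced frame has $100$ facets of the same size $n$. Then some
frame with the same sizes contains a bundle of size $n$ with stabilizer of order
$n$, or two bundles of size $n$ with stabilizer of order $2n$.
\end{Prop}

\begin{proof}
We look only at these $100$ facets. Call two of them $\Gamma,\alpha$
\emph{symmetric} if all slots of $\Gamma$ have the same forward gap $d$ and the
same backward gap $e$ to $\alpha$. As the sizes agree, consecutive slots of
$\alpha$ then differ by $d+e$. So both facets occupy a single coset of a group
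of order $2n$.

Their weights are constant, too. Consider the function
$h\mapsto\lambda(h+d)$ on the slots of $\Gamma$. By uniformity, averaging it
over the edges of $\Gamma$ gives a multiple of $\lambda(h)$, and averaging the
result over the edges of $\alpha$ gives a multiple of $\lambda(h+d)$. Both
averages are orthogonal projections that preserve the sum. Hence $\lambda(h+d)$
is proportional to $\lambda(h)$. So is $\lambda(h-e)$, and thus $\lambda$ is
constant. We may therefore assume that no symmetric pair occurs in what follows.

Call $\Gamma$ \emph{marked} by $\alpha$ if exactly one end of each of its edges
precedes $\alpha$. By Lemma~\ref{ends} at most two of our facets precede a given
one, and at most two follow it. Start without adjacent slots. Choose two facets
$\Gamma,\alpha$ that are adjacent to none of the $100$. They are not symmetric,
so after some twists at $\alpha$ the facet $\Gamma$ is marked by $\alpha$. All
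new adjacencies are between $\alpha$ and other facets. A facet that was marked
before is either still marked in the same way, or it precedes $\alpha$. In the
second case it is marked by $\alpha$, since $\Gamma$ takes half of the places.
Each step uses up at most five isolated facets, so we can mark $15$ facets.
Among them choose three, none of which equals or precedes the marker of another.

By Lemma~\ref{ends} the slots of each of the three facets fall into two
\emph{parts}, each containing one end of every edge. On a part, the signals with
respect to the other two facets, divided by the weight, are constant. Since no
pair is symmetric, the two parts of a facet are distinguished by their pair of
gaps to either of the other two facets.

For a part $\tau$ let $d$ be the smaller of its two forward gaps. Then $\tau+d$
lies in a second facet and has constant gaps to the third. So $\tau+d$ is a
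part, which we call the successor of $\tau$. The weights on it are proportional
to those on $\tau$. Let $\tau$ lie on a cycle of the successor map, and let $p$
be the sum of the gaps along the cycle. Then $\tau+p=\tau$. A step from $h$ to
$h+d$ skips, among the slots of the three facets, only slots that come after a
slot of the same facet. The slots of $\tau$ are not of this kind, because $\tau$
is a successor. So consecutive slots of $\tau$ differ by $p$, and $\tau$ is a
coset of the group $H$ of order $n$. Translation by $p$ multiplies its weights
by a constant, so they are equal.

Every part is carried by the successor map onto such a $\tau$. Hence the three
facets are $H$-bundles, and their stabilizers have order $n$ or $2n$.
\end{proof}

Let $H_1$ and $H_2$ be the subgroups of order $\mu$ and $2\mu$, if they exist. A
\emph{half} is a minimal facet that has one type for $H_2$, with two different
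cosets.

\begin{Lemma}\label{half}
\begin{itemize}
\item[i)] No reduced frame contains both a half and an $H_2$-bundle of size
$2\mu$.
\item[ii)] If a frame contains a half $P$ and two $H_2$-bundles of size $\mu$,
then $P$ is a bundle with stabilizer $H_1$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $P$ have the slots $O\subset B$ and $O'\subset B'$, where $B$ and $B'$ are
cosets of $H_2$. The index $m$ of $H_2$ is odd.

i) Twist at $P$. When a coset of the bundle first reaches $B$ or $B'$, only half
of its ends slide. By uniformity the two cosets $Y,Y'$ of the bundle reach $B$
and $B'$ at the same time. The same holds backwards, with $B$ and $B'$
exchanged. So $Y'-Y=B'-B=Y-Y'$ in $\ZZ/m$, which is impossible.

ii) Let $a$ and $b$ be the distances from $B$ to $B'$ and from $B'$ to $B$.
Choose the names so that one of the two bundles, $\beta$, lies in the arc of
length $b$. We may assume $b\neq a+1$. Indeed, suppose that both bundles lie in
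an arc longer by one than the other arc. Twisting at one of them until one of
$B,B'$ has slid leaves the other bundle in the shorter arc.

Twist at $P$. As $\beta$ is minimal, it is $P$-uniform. So when it passes $B$,
one end of each edge goes to $B\sms O$ and the other one to $O'+1$. The first
family precedes $B'$ after $a-1$ more steps, and the second precedes $B$ after
$b-2$ steps. These times differ. So the family that arrives first slides
entirely or not at all, and it continues to do so at least until the other one
has arrived. Hence the same holds for that one. We obtain
$O+a\in\{O',B'\sms O'\}$ and $O'+b\in\{O,B\sms O\}$. Since $m=a+b$ generates
$H_2$, we have $O+m=B\sms O$. So $O$ and $O'$ are cosets of $H_1$.
\end{proof}

\begin{Prop}\label{anchor}
Some diagram contains a frame $\cA$ of $H$-bundles of one of the following
kinds:
\begin{itemize}
\item[(A)] $H=H_1$, and $\cA$ has $k$ facets, at least one with stabilizer
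$H_1$.
\item[(B)] $H=H_2$, $\cA$ has $2k$ facets of size $\mu$, and no frame of kind
{\rm (A)} exists.
\item[(C)] $H=H_2$, and $\cA$ has $k$ facets of size $2\mu$ and $j\geq1$ facets
of size $\mu$, where $j<2k$ is the largest number of minimal facets in any
frame.
\end{itemize}
\end{Prop}

\begin{proof}
Suppose that there is no frame of kind (A). If there is a frame of $2k$ minimal
facets, it is reduced, and we apply Proposition~\ref{periodic}. A bundle with
stabilizer $H_1$ would give a frame of kind (A) by Corollary~\ref{onetype}. So
we get two $H_2$-bundles. By the same corollary the other facets are
$H_2$-bundles or halves. If there were halves, Lemma~\ref{half} ii) would give a
frame of kind (A). So we have (B).

Otherwise extend a frame of $j$ minimal facets by $k$ facets, using
Proposition~\ref{extend}, and pass to a reduced frame. By \eqref{sizes} the $k$
further facets have size $2\mu$. As $4\mu$ does not divide $N$,
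Proposition~\ref{periodic} gives an $H_2$-bundle of size $2\mu$. Now (C) follows
from Corollary~\ref{onetype} and Lemma~\ref{half} i).
\end{proof}

We call $\cA$ the \emph{anchor}. Its facets, apart from the $j$ minimal ones in
case (C), are the \emph{probes}.

\section{Periodicity of the whole diagram}\label{secper}

\begin{Lemma}\label{find}
Every class $\Gamma$ over the anchor contains a good $H$-bundle. If $|H|$ is
even, this also holds over the anchor with one probe omitted.
\end{Lemma}

\begin{proof}
We twist only at facets of the anchor, which are good. So by Lemma~\ref{good} it
suffices to reach a diagram in which a subset of $\Gamma$ is a facet and an
$H$-bundle.

Let $\Gamma$ be a class over a subframe $\cA'$, and let $\alpha\in\cA'$. After
$n$ twists at $\alpha$, Lemma~\ref{lift} gives coordinates $x_\gamma(n)$ and a
class $\Gamma(n)\subset\Gamma$ over $\cA'\sms\{\alpha\}$. If $e_\gamma(n)$ is
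the number of ends of $\gamma$ that slide in the next twist, then
\begin{equation}\label{slope}
x_\gamma(n+1)=-x_\gamma(n)-e_\gamma(n)/\lambda_\gamma .
\end{equation}

Call a probe $\alpha\in\cA'$ \emph{admissible} if on average at most
$|\Gamma|/2$ ends of $\Gamma$ slide per twist. Otherwise at least $|\Gamma|/4$
ends have a signal of period at most $8$. A given slot has such a signal for at
most $8$ probes. So in any diagram all but $64$ probes are admissible.

Suppose that, after some twists at probes in $\cA'$, there is an admissible
$\alpha$ with $\Gamma(n)\neq\Gamma$ for some $n$. We then remove $\alpha$ from
$\cA'$ and replace $\Gamma$ by one of the $\Gamma(n)$, chosen as follows.

If $\Gamma(n)\neq\Gamma$ for all $n$, choose $n$ such that at most $|\Gamma|/2$
edges slide. By \eqref{slope} all edges of $\Gamma(n)\cap\Gamma(n+1)$ slide. So
one of these two sets has size at most $\frac34|\Gamma|$, and we take it. There
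are at most $\log_{4/3}(2g)$ such steps.

Otherwise, up to the mirror image, $\Gamma(n)=\Gamma\neq\Gamma(n+1)$ for some
$n$. We take $\Gamma(n+1)$, which is the set where $e_\gamma(n)/\lambda_\gamma$
is maximal. Label the cosets by real numbers that move along with them. Assign
to an edge the point of $\RR^3$ formed by its two labels and its weight. Then
$\Gamma(n+1)$ consists of the edges whose points lie in a union of at most four
lines and four points. So the space of polynomials of degree at most $8$ that
vanish on $\Gamma$ grows, and there are at most $165$ such steps.

We make one exception, in case (A). If $\alpha$ is, at the chosen time, the only
facet of $\cA'$ with stabilizer $H_1$, we move to that diagram, keep $\alpha$ in
$\cA'$ and no longer count it as a probe. All other facets are then
$H_2$-bundles, and twists at them preserve the stabilizer of $\alpha$.

When the process stops, more than $300$ probes are left, and more than $k$ in
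case (B). In every diagram that we can reach, $\Gamma$ is uniform with respect
to all admissible probes. At most two probes precede a given one. So
Corollary~\ref{onetype} applies, and $\Gamma$ has one type for the stabilizer of
some probe.

\emph{Case} (A). The weights are equal, and at most two pairs of $H_1$-cosets
occur. If there are two, take $\alpha\in\cA'$ with stabilizer $H_1$. Within each
of the two types the range of the $x_\gamma(n)$ does not depend on $n$. If every
$\Gamma(n)$ met both types, \eqref{slope} would show that their sequences
$e_\gamma(n)$ differ by a constant. This contradicts Lemma~\ref{separate}. So we
may assume that $\Gamma$ has one type for $H_1$. It contains a facet, which has
at least $\mu$ edges. So it is a facet and an $H_1$-bundle.

\emph{Cases} (B) \emph{and} (C). Now $|\Gamma|\leq2\mu$. Suppose that
$\Gamma(0)\neq\Gamma$ for some $\alpha\in\cA'$. All edges slide equally, so
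$\Gamma(0)$ and $\Gamma(1)$ are disjoint. Both contain facets. Hence $\Gamma(0)$
is a half, and it forms a frame with $\cA'\sms\{\alpha\}$. In case (B),
Lemma~\ref{half} ii) gives a frame of kind (A). In case (C) the maximality of
$j$ forces $|\alpha|=\mu$. The frame then has $j$ minimal facets, so it is
reduced by \eqref{sizes}, contrary to Lemma~\ref{half} i).

So $\Gamma$ is a facet and forms a frame with $\cA'$. In case (C), \eqref{sizes}
and the maximality of $j$ give $|\Gamma|=2\mu$. In case (B) the probes are
$\Gamma$-uniform. When a probe first slides along $\Gamma$, the runs are single
edges, and one or both ends of every edge slide. So $|\Gamma|$ is $\mu$ or
$2\mu$, and a half is excluded as before. In both cases $\Gamma$ is an
$H_2$-bundle.
\end{proof}

\begin{Thm}\label{diagram}
In every diagram, every edge belongs to a good $H$-bundle.
\end{Thm}

\begin{proof}
The property is preserved by all twists, so it suffices to prove it for one
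diagram. We start with a diagram containing the anchor. Call an edge and its
slots \emph{bad} if it lies in no good $H$-bundle. The bad slots form a union of
cosets.

By Lemma~\ref{find} the sums of the good bundles span $c^\perp$. Represent $c$
by the sum $u$ of the top boundaries of the cylinders, weighted by the heights.
This cycle is positive on every edge. Write $u=z+\partial b$, where $z$ is a
combination of good bundles and $b$ is a function on the cylinders. On an edge,
$\partial b$ is the value above minus the value below. So $z\geq u>0$ on the top
boundary of a cylinder where $b$ is maximal. This circle has no bad edge.

We assign a slot $h$ to the boundary circle through the sector between $h-1$ and
$h$. The circles are then the orbits of $h\mapsto h'+1$, where $h'$ is the other
slot of the edge. The two slots of an edge give its two sides. Let $\Phi$ be the
union of the $H$-translates of the slots of the circle just found. It is a union
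of circles and has no bad slot. The sum of these circles is a combination of
good bundles, hence tangent. By \eqref{core}, \emph{every cylinder has a
boundary circle in $\Phi$.}

If $|H|$ is odd, $H$ preserves parity. Then $\Phi$ consists of all top
boundaries, and we are done. So let $|H|$ be even, with odd index $m$, and
suppose that there are bad edges.

\emph{The vectors of the good bundles are a basis of $c^\perp$.} A relation
gives a combination $z=\partial b$ of good bundles. As a function of the slot,
$b$ satisfies $b(h+1)-b(h)=\pm(-1)^hz(h)$, and $z$ has period $m$. After adding
a constant we have $b(h+m)=-b(h)$. So $b$ has one value $b_0$ on the cylinders
whose top is in $\Phi$, and the value $-b_0$ on those whose bottom is in $\Phi$.
A bad edge has a cylinder of the first sort above it and one of the second sort
below it. As $z$ vanishes there, $b=0$.

Call a good bundle \emph{inner}, \emph{mixed} or \emph{outer} if all, half or
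none of its slots lie in $\Phi$. Let $P$ be a good bundle that is a probe or
lies outside the anchor. By Lemma~\ref{find} every edge has a non-negative
coordinate on $P$. The sum of the vectors over the slots outside $\Phi$ is
$\theta$ times the sum over $\Phi$, where $\theta\leq1$, since both are
multiples of $c$. Comparing the coordinates on $P$ we find:
\begin{equation}\label{mixed}
\text{$P$ is not outer, and if it is mixed, all bad edges have coordinate zero
on $P$.}
\end{equation}

Call a good bundle \emph{movable} if it belongs to the anchor or is a class over
the anchor. Twists at movable bundles preserve the anchor and everything said so
far. Every bad coset slides along a given movable bundle at some time. Just
before and just after that twist, the bundle shares a side with a bad edge, so
it is not inner. In case (B) a probe would then be outer, a contradiction.

In the other cases choose, among the diagrams obtained by such twists, one in
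which $\Phi$ has the fewest slots. Then no movable bundle is inner, and all
probes are mixed. Let $B$ be a bad coset. Twist at a probe $\alpha$ until $B$
precedes $\alpha$. The probe is mixed now and after the next twist. So the other
coset preceding $\alpha$ has both sides in $\Phi$, and it belongs to an inner
bundle $P_B$. By \eqref{mixed} the coordinate of a bad edge on $\alpha$ is zero
at both times. Therefore:
\begin{equation}\label{coord}
\text{the coordinate of a bad edge on $P_B$ is proportional to its number of
ends in $B$.}
\end{equation}
The factor is positive. Coordinates outside the anchor do not change under
twists at probes, so \eqref{coord} holds for all bad cosets at once.

Fix $B$ and $\alpha$ as above, with $B$ preceding $\alpha$. The bundle $P_B$ is
not movable. So the class over the anchor that contains it is $P_B\cup J$, where
$J$ is a non-empty set of bad edges. Each of them has an end in $B$. If one of
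them has an end in a coset $B'\neq B$, then $P_{B'}=P_B$. By \eqref{coord} all
edges at $B$ then go to $B'$. Otherwise all edges of $J$ have both ends in $B$.

Two bad edges with the same pair of cosets have the same vector. Indeed, let $P$
be a good bundle, and let $\psi$ be the function on slots that jumps by $(-1)^h$
at the slots $h$ of $P$, normalized by $\psi(h+m)=-\psi(h)$. The intersection
number of a bad edge $\{h,h'\}$ with the sum of $P$ is
$(-1)^h\psi(h)+(-1)^{h'}\psi(h')$, up to a fixed sign. It depends only on the
cosets. So the two vectors differ by a multiple of $c$. This multiple is zero by
\eqref{mixed}, since $c$ has a positive coordinate on $\alpha$. Hence $J$ is an
$H$-bundle between $B$ and $B'$, or a set of edges within $B$ with equal
vectors.

\emph{Case} (C). Twist at a minimal facet of the anchor. It occupies one coset,
so when $B$ slides along it, $P_B$ does not. By \eqref{slope} and
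Lemma~\ref{lift}, $J$ is a facet just before or just after this twist. So
$|J|\geq\mu$, and $J$ is an $H$-bundle in both situations. By Lemma~\ref{good}
it is good, a contradiction.

\emph{Case} (A). By \eqref{mixed} the set $P_B\cup J$ is a facet and forms a
frame with $\alpha$. Apply the inverse twist at this facet. Bad slots are not
adjacent to inner ones. So one end of every edge of $\alpha$ slides along one
edge of $P_B$, and the other end slides if and only if it follows a slot of $J$.
As $\alpha$ is minimal, it is uniform, and so all slots of $B$ belong to $J$.
Thus $J$ is an $H$-bundle. Before and after the twist, $\alpha$ is a facet and a
bundle, hence good. Its two sums differ by a multiple of the sum of $P_B$ and a
non-zero multiple of the sum of $J$. So $J$ is good, again a contradiction.
\end{proof}

\section{The classification}\label{secproof}

Theorem~\ref{diagram} attaches a group $H$ to each class of diagrams under
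twists. It remains to extend the covering of ribbon graphs over the cylinders.
For this purpose we apply the theorem in a second direction.

\begin{Lemma}\label{partner}
For every surface in $\cM$, one of these groups $H'$ has the following property.
If a horizontal saddle connection starts at the prong $h$ and ends at $h'$, then
at each prong of $h+H'$ there starts a saddle connection of the same length that
ends in $h'+H'$.
\end{Lemma}

\begin{proof}
Suppose that the horizontal saddle connections of a horizontally periodic
surface are partitioned into $H'$-bundles. On a nearby surface in $\cM$, a
horizontal separatrix of bounded length runs along them. At each vertex it
passes to the left, passes to the right or stops. Which of these happens is
decided by the imaginary part of the period of the edges traversed so far. So
separatrices starting in the same coset pass through the same cosets and stop
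together, with equal vectors. Apply this twice in Lemma~\ref{special}: first to
pass from the special surface to $X_1$, then to pass from $X_1$ to the horocycle
orbit.
\end{proof}

\begin{Thm}\label{main}
An orbit closure $\cM\subset\Omega M_g(2g-2)$ of rank at least $C(\log g)^2$ is
one of the loci {\rm (i)}, {\rm (ii)}, {\rm (iii)} of the introduction.
\end{Thm}

\begin{proof}
Choose the class of diagrams for which $|H|$ is smallest. By
Proposition~\ref{anchor} it contains a diagram with a facet $P$ that is a bundle
with stabilizer $H$. The $H$-translates of the slots of any boundary circle form
a union of circles with tangent sum. By \eqref{core} the number of its circles
on a cylinder is proportional to the height. So there are one or two such
unions, each meets every cylinder, and all heights are equal.

Let $x$ define the flat $P$, and let $v\in V$ satisfy
$\langle\ell_P,v\rangle=1$ and $\langle c,v\rangle=0$. For small $\ve$, the
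edges of $P$ are the shortest saddle connections on $x+i(c+\ve v)$, and they are
vertical. The horizontal cylinders persist. Adding a multiple of $c$ to $x$ we
may assume that a vertical saddle connection $e$ crosses one of them once.

Apply Lemma~\ref{partner} in the vertical direction. The group $H'$ preserves
the prongs of $P$. So $H'\subset H$, and $H'=H$ by minimality. Hence every
cylinder is crossed by a saddle connection $e_i$ that has the same period as $e$
and joins corners equivalent under $H$ to those of $e$. For a fixed choice of
the homology classes this holds on an open set of pairs $(x,\ve)$ with $x$
orthogonal to $\ell_P$ and $\ell(e)$. These $x$, together with $c$ and $v$, span
$V$. Therefore $\ell(e_i)=\ell(e)$.

Let $H_0\subset H$ be the largest subgroup of odd order. The ribbon graph of the
special surface covers the graph whose slots are the cosets of $H_0$. We have
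just shown that the heights and twists of the cylinders are compatible with this
covering. So it extends to a translation covering $\pi:X\to Y$, branched only
over the single zero of $Y$. If $H=H_0$, then $Y$ has one horizontal cylinder,
and we put $W=H_1(Y,\RR)$. Otherwise $H/H_0$ gives an involution of $Y$ with
derivative $-1$, and $Y$ has one cylinder or two cylinders exchanged by it. We
then let $W$ be the anti-invariant part of $H_1(Y,\RR)$.

The edges and the $e_i$ generate $H_1(X,\RR)$, and equivalent ones have equal
vectors. So $V$ is contained in the transfer $\pi^*W$. Conversely, the sums of
the bundles are tangent, and they span a hyperplane in $\pi^*W$. Both spaces
have even dimension, so $V=\pi^*W$.

In the first case $W$ is the tangent space to the stratum of $Y$. In the second
case it is the tangent space to the stratum of the quotient quadratic
differential, which has one zero of odd order and simple poles. Hence $\cM$
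agrees with the corresponding locus of covers on an open set, and therefore
everywhere.
\end{proof}

\begin{Cor}\label{gap}
Let $\cM\subset\Omega M_g(2g-2)$ be an orbit closure of rank
$r\geq C(\log g)^2$. Then $\cM$ is defined over $\QQ$. If $r<g/2$, it consists
of covers of one-forms of smaller genus.
\end{Cor}

\begin{proof}
The space $\pi^*W$ is rational. In case (i) the rank is $g$. In case (ii) the
involution has fixed points, so the quotient has genus at most $g/2$ and the
rank is at least $g/2$.
\end{proof}

The genus enters the proof only through Proposition~\ref{extend} and the number
of steps in Lemma~\ref{find}.

\begin{Q}
Suppose that the generic surface in $\cM$ is not a translation cover of a
surface of smaller genus. Does Proposition~\ref{extend} then hold with a bound
on $r$ that depends only on $\dim F$?
\end{Q}

\end{document}
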